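\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\gen}{\mathfrak{g}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title{The spacetime Penrose inequality for asymptotically locally hyperbolic initial data of higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a sharp Penrose inequality for three-dimensional initial data sets with cosmological constant $-3$ whose conformal infinity has any positive genus. The second fundamental form is arbitrary apart from its decay, the boundary is only weakly trapped, and the mass may have either sign. Lee and Neves obtained the inequality for time-symmetric data with nonpositive mass aspect, with the supremum of the mass aspect in place of the mass. Our result follows from a sharp quasi-local inequality for compact regions.
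\end{abstract}

\section{Introduction}

Penrose's inequality bounds the mass of an initial data set from below in terms of the area needed to enclose a trapped surface. For time-symmetric, asymptotically flat data it is due to G.~Huisken and T.~Ilmanen \cite{HI}, who count one component of the horizon, and to H.~Bray \cite{Bray}, who counts all of them. Recent preprints of OpenAI remove time symmetry, both for asymptotically flat data \cite{O-flat,O-graph,O-charge} and for asymptotically anti-de Sitter data with spherical infinity \cite{O-max,O-ads}. This paper concerns a conformal infinity of positive genus. The main case is genus at least two, where black holes can have negative mass.

\begin{defin}
An \emph{initial data set} $(M,g,K)$ is a connected oriented $3$-manifold with compact boundary, a $C^2$ metric $g$, and a $C^1$ symmetric two-tensor $K$. Set
\[
2\sigma=R+(\tr K)^2-|K|^2,\qquad J=\Div\big(K-(\tr K)g\big).
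\]
The \emph{dominant energy condition}, with cosmological constant $-3$, is $\sigma\ge|J|-3$.

On a boundary component, $H$ is the mean curvature for the normal pointing \emph{out of} $M$, and $P$ is the tangential trace of $K$. The component is \emph{weakly trapped} if $H\ge P$ everywhere on it, or if $H\ge-P$ everywhere on it. In other words, the future or the past null expansion in the direction of $M$ is nonpositive.
\end{defin}

\begin{defin}
Let $(\hat\Sigma,\hat g)$ be a closed surface of genus $\gen\ge1$, constant curvature $\hat k\in\{0,-1\}$, and area $4\pi\max\{1,\gen-1\}$. Let $b=(\hat k+\rho^2)^{-1}d\rho^2+\rho^2\hat g$. An initial data set is \emph{asymptotically locally hyperbolic} if, outside a compact set, it is $(\rho_0,\infty)\times\hat\Sigma$ with
\[
g=b+\rho^{-1}\mathbf h+o_1(\rho^{-3}),\qquad |K|=o(\rho^{-3/2}).
\]
The subscript means that the bound holds for the $b$-norms of the tensor and of its first covariant derivative. Here $\mathbf h$ is a symmetric two-tensor on $\hat\Sigma$, possibly depending on $\rho$, such that $\rho^{-1}\mathbf h=O_1(\rho^{-3})$ and, uniformly as $\rho\to\infty$,
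\[
\tfrac34\tr_{\hat g}\mathbf h\to\mu,\qquad \rho\,\partial_\rho\tr_{\hat g}\mathbf h\to0 .
\]
The function $\mu$ is the \emph{mass aspect}, and its average $m$ is the \emph{mass}.
\end{defin}

The models are the Kottler spaces, given by $K=0$ and
\[
g=V^{-2}dr^2+r^2\hat g,\qquad V^2=r^2+\hat k-\frac{2m}{r},\qquad r\ge r_m,
\]
where $r_m$ is the largest zero of $V$. They have a horizon when $\hat k=0$ and $m>0$, and when $\hat k=-1$ and $m>-\frac1{3\sqrt3}$.

Some topological hypothesis is needed, as the solitons of Horowitz and Myers \cite{HM} show. We use the following one.

\begin{defin}
A \emph{marking} is a class $\alpha\in H^2(M;\mathbb Z)$ that is nonzero on $\{\rho\}\times\hat\Sigma$ and vanishes on every closed, connected, oriented, embedded surface of genus less than $\gen$. A closed, connected, oriented, embedded surface is \emph{essential} if $\alpha$ is nonzero on it. The \emph{enclosing area} $A$ is the infimum of the areas of essential surfaces.
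\end{defin}

\begin{remark}
The number $A$ is positive, since $\alpha$ is represented by a bounded closed form. Any retraction of $M$ onto $\{\rho\}\times\hat\Sigma$ gives a marking, because a surface of smaller genus has no map of nonzero degree to $\hat\Sigma$. If $M\cong[0,\infty)\times\hat\Sigma$, then $A$ is the least area needed to enclose $\partial M$. It is known that without time symmetry one must use an enclosing area rather than the area of the horizon \cite{BenDov}.
\end{remark}

Our main result is the following.

\begin{thm}[Spacetime Penrose inequality]\label{main}
Let $(M,g,K)$ be a marked, asymptotically locally hyperbolic initial data set with conformal infinity of genus $\gen\ge1$. Suppose that the dominant energy condition holds and that each component of $\partial M$ is weakly trapped. Then
\begin{equation}\label{penrose}
m\ \ge\ \frac1\gamma\sqrt{\frac{A_+}{16\pi}}\left(1-\gen+\frac{A_+}{4\pi}\right),
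\end{equation}
where $A_+=\max\{A,\frac{4\pi}{3}(\gen-1)\}$ and $\gamma=(\max\{1,\gen-1\})^{3/2}$.
\end{thm}

Every Kottler space with a horizon gives equality. One cannot write $A$ in place of $A_+$. Indeed, in a Kottler spacetime with $m<0$, consider a slice $t=\xi(r)T(x)$. Take $\xi$ compactly supported, with $0\le\xi\le r/V$ and equality at some $r_1$. Take $T$ uniformly small, with $|dT|_{\hat g}$ less than $1$ but close to $1$ off a set of small measure. The mass is unchanged, while $\{r=r_1\}$ has arbitrarily small area.

\begin{cor}\label{pmt}
Under the hypotheses of Theorem \ref{main}, $m>0$ if $\gen=1$, and $m\ge-\frac1{3\sqrt3}$ if $\gen>1$. In both cases $A\le|\hat\Sigma|\,r_m^2$.
\end{cor}

\begin{proof}
Write $A_+=|\hat\Sigma|r^2$. Then \eqref{penrose} says that $2m\ge r^3+\hat kr$. We have $r>0$ and $r^2\ge-\hat k/3$, and the right side is increasing in that range.
\end{proof}

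The closest earlier result is that of D.~Lee and A.~Neves \cite[Theorem 1.1]{LN}. They assume that $K=0$, that $\partial M$ is an outermost minimal surface with a component $\partial_1M$ of genus $\gen$, and that $\sup\mu\le0$. They prove \eqref{penrose} with $\sup\mu$ in place of $m$ and $|\partial_1M|$ in place of $A_+$. The version with $m$ goes back to a conjecture of Chru\'sciel and Simon \cite{CS}. It is proved for graphs in \cite{dLG,GWWX}; see \cite{Gravel} for a recent discussion. For $\gen=1$ and general $K$, a positive energy theorem was proved by Alaee, Hung and Khuri \cite{AHK}. The next corollary shows that Theorem \ref{main} contains the inequality of Lee and Neves in positive genus.

\begin{cor}\label{riem}
Let $(M,g,0)$ be asymptotically locally hyperbolic with $R\ge-6$. Suppose that $\partial M$ is an outermost minimal surface with a component $\partial_1M$ of genus $\gen\ge1$. Then \eqref{penrose} holds with $A_+=|\partial_1M|$.
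\end{cor}

\begin{proof}
As in \cite[Section 3]{LN}, pass to the exterior region, whose boundary is minimal and whose interior has no compact minimal surfaces. Let $\alpha$ be intersection with a ray from $\partial_1M$ to infinity. We use \cite{MSY} as in the proof of \cite[Lemma 3.3]{LN}. Minimizing area in the isotopy class of a closed surface produces, after compressions, parallel copies of boundary components and a null-homologous piece. If $\alpha$ is nonzero on the surface, a copy of $\partial_1M$ occurs. The surface then has genus at least $\gen$ and area at least $|\partial_1M|$. So $\alpha$ is a marking and $A=|\partial_1M|$. Stability of $\partial_1M$ gives $A\ge\frac{4\pi}3(\gen-1)$.
\end{proof}

Two questions are not settled here. As in \cite{HI,LN}, the area is that of a connected surface, so further spherical horizons are allowed but their areas are not added to $A$. Also, we do not characterize equality, which Lee and Neves do in their setting.

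Inverse mean curvature flow need not detect the mass at a hyperbolic infinity \cite{Neves}, and we do not use it. We reduce Theorem \ref{main} to an inequality for compact regions, whose proof has two steps.

The first step replaces $(g,K)$ by a larger metric with scalar curvature almost at least $-6$. It descends from the Jang reductions of Schoen and Yau \cite{SY} and Bray and Khuri \cite{BK}. Coupling a graph to a conformal factor that has a floor, by a system with a rank-one structure, and separating the trapped region by the height of the graph, are ideas found in \cite{O-graph,O-charge}. We claim no novelty for this mechanism. We need it on a compact region, with pointwise control of the outer mean curvature, and we prove that version in full. No theorem of those preprints is assumed.

The second step moves surfaces of prescribed mean curvature inward from the outer boundary. Monotonicity of the Hawking mass along stable constant mean curvature surfaces is an idea from Bray's thesis \cite{BrayThesis}. We implement it with Gromov's $\mu$-bubbles \cite{Gromov}; compare J.~Zhu \cite{Zhu} and the shielding argument of \cite{LUY}.

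\section{A quasi-local inequality}

Define
\[
\mm(x,h)=\sqrt{\frac{x}{16\pi}}\left(1-\gen+\frac{(4-h^2)x}{16\pi}\right).
\]
This is the Hawking mass of a surface of genus $\gen$, area $x$ and constant mean curvature $h$. Note that $\min_{x\ge A}\mm(x,0)=\mm(A_+,0)$. On a compact manifold with a distinguished boundary component $S$, markings and the enclosing area are defined as before, with $S$ in place of $\{\rho\}\times\hat\Sigma$.

\begin{thm}[Quasi-local Penrose inequality]\label{local}
Let $(\Omega,g,K)$ be a compact initial data set satisfying the dominant energy condition. Let $S$ be a boundary component of genus $\gen\ge1$ for which $\Omega$ is marked, and suppose that the other boundary components are weakly trapped. If $H\ge\sqrt{h_0^2+P^2}$ on $S$ for a constant $h_0\in(0,2]$, then
\[
\mm(|S|,h_0)\ge\mm(A_+,0).
\]
\end{thm}

Nothing is assumed about the induced metric of $S$. Equality holds for the regions $\{r\le r_1\}$ of a Kottler space.

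\subsection{Proof of Theorem \ref{main}}

Fix $m'>m$, with $m'>0$ if $\hat k=0$, and choose a smooth function $\mu'>\mu$ with average $m'$. Since $\hat k\le0$, there is a smooth $\varphi$ of average zero with
\[
\Delta_{\hat g}\varphi+2\hat k\varphi=2(m'-\mu').
\]
For large $r$ let $S_r=\{\rho=r+\varphi\}$. Its mean curvature in the metric $b$ is
\[
\frac{2\sqrt{\hat k+\rho^2}}{\rho}-\frac{\Delta_{\hat g}\varphi}{\rho^3}+O(\rho^{-4})
=2+\frac{\hat k}{r^2}-\frac{\Delta_{\hat g}\varphi+2\hat k\varphi}{r^3}+O(r^{-4}).
\]
Passing from $b$ to $g$ changes the mean curvature of a level set of $\rho$ by
\[
\tfrac12\rho\,\partial_\rho(\rho^{-3}\tr_{\hat g}\mathbf h)+o(\rho^{-3})=-2\mu\rho^{-3}+o(\rho^{-3}).
\]
The same holds for $S_r$, whose normal and second fundamental form differ from those of the level sets by $O(r^{-2})$. Hence
\[
H=2+\frac{\hat k}{r^2}-\frac{2m'}{r^3}+\frac{2(\mu'-\mu)}{r^3}+o(r^{-3}),\qquad P^2=o(r^{-3}).
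\]
So for large $r$, Theorem \ref{local} applies to the region inside $S_r$, with
\[
h_0^2=4\left(1+\frac{\hat k}{r^2}-\frac{2m'}{r^3}\right)\in(0,4).
\]
The enclosing area of this region is at least $A$. Since $\varphi$ has average zero, $|S_r|=|\hat\Sigma|s^2$ with $s^2=r^2+O(1)$. Thus
\[
\mm(A_+,0)\le\mm(|S_r|,h_0)=\frac{\gamma s}2\left(\hat k\Big(1-\frac{s^2}{r^2}\Big)+\frac{2m's^2}{r^3}\right)\longrightarrow\gamma m'.
\]
If $\hat k=0$, the left side is positive and $m'>\max\{m,0\}$ is arbitrary, so $m>0$. In both cases we may now let $m'\downarrow m$. \qed

\section{Proof of Theorem \ref{local}}

The following proposition eliminates $K$. It is proved in Section \ref{deformation}.

\begin{prop}\label{deform}
Assume the hypotheses of Theorem \ref{local}. For every small $\eta>0$ there are a compact smooth domain $\Omega_0\subset\Omega$ having $S$ as a boundary component, a smooth metric $\tilde g\ge(1-\eta)g$ on $\Omega_0$, and smooth functions $0<\omega\le1$, $\psi\ge0$ and $0\le\vartheta\le1$ with the following properties. All quantities not marked otherwise refer to $\tilde g$.
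\begin{itemize}
\item[(a)] $|S|\le|S|_g+\eta$. On $S$ we have $H\ge(h_0-\eta)\omega+\psi$, and on $\partial\Omega_0\smallsetminus S$ we have $H+\psi>0$.
\item[(b)] For every constant $h\in[0,2]$,
\[
\tfrac12R+\tfrac34(h\omega+\psi)^2-|\nabla(h\omega+\psi)|\ge\tfrac34h^2-3-\eta-27\vartheta .
\]
\item[(c)] $\omega\ge1-\vartheta$, and $\int_S\vartheta+\int_{\Omega_0}|\nabla\vartheta|\le\eta$.
\end{itemize}
\end{prop}

The function $\psi$ keeps our surfaces away from the inner boundary. The function $\vartheta$ marks a small exceptional set, outside which $\omega=1$. For the rest of this section we work in $(\Omega_0,\tilde g)$, and $C$ depends only on $A$, $|S|_g$ and $\gen$. For $L\ge1$ put
\[
\mm_L(x,h)=\sqrt{\frac{x}{16\pi}}\left(1-\gen+\frac{(4L-h^2)x}{16\pi}\right),\quad
q_L(x,h)=4\pi(1-\gen)+\tfrac34(4L-h^2)x .
\]
Then
\begin{equation}\label{dm}
d\mm_L=\frac{q_L\,dx-hx^2\,dh}{8\pi\sqrt{16\pi x}} .
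\end{equation}

\subsection{Surfaces of prescribed mean curvature}

\begin{defin}
Let $\Omega'\subset\Omega_0$ be a compact smooth domain, possibly disconnected, let $\Sigma'$ be an essential component of $\partial\Omega'$, and let $h'\in(0,2]$. The triple $(\Omega',\Sigma',h')$ is \emph{admissible} if
\begin{gather*}
H\ge h'\omega+\psi\ \text{ on }\Sigma',\qquad H+\psi>0\ \text{ on }\partial\Omega'\smallsetminus\Sigma',\\
|\Sigma'|\le|S|,\qquad \int_{\Sigma'}\vartheta+\int_{\Omega'}|\nabla\vartheta|\le\eta .
\end{gather*}
\end{defin}

By Proposition \ref{deform}, $(\Omega_0,S,h_0-\eta)$ is admissible. Given an admissible triple and $h\in(0,h')$, we minimize
\[
\cF_h(D)=|\partial D\smallsetminus\Sigma'|+\int_D(h\omega+\psi)
\]
among sets $D\subset\Omega'$ of finite perimeter that contain a neighborhood of $\Sigma'$ and miss a neighborhood of the rest of $\partial\Omega'$. We have $H>h\omega+\psi$ on $\Sigma'$ and $H>-(h\omega+\psi)$ on the rest, so both parts of the boundary are strict barriers. By the standard existence and regularity theory for $\mu$-bubbles \cite{Gromov}, there is a minimizer $D_h$, and $\Sigma_h=\partial D_h\smallsetminus\Sigma'$ is a smooth closed surface in the interior of $\Omega'$. Its mean curvature is $h\omega+\psi$ for the normal $\nu$ pointing into $D_h$. Since it is homologous to $\Sigma'$, it has an essential component.

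Choose one minimizer for each $h$, and set $x(h)=|\Sigma_h|$ and $v(h)=\int_{D_h}\omega$. For a component $\Sigma$ of $\Sigma_h$, the second variation of $\cF_h$ with unit speed is
\[
I(\Sigma)=-\int_\Sigma\Big(|\mathrm{II}|^2+\ric(\nu,\nu)+\partial_\nu(h\omega+\psi)\Big)\ge0 .
\]

\begin{lem}\label{bubbles}
There is $L\in[1,1+C\eta]$ such that the following hold for every admissible triple.
\begin{itemize}
\item[(i)] $x(h)\le|\Sigma'|$, and $x(h_2)-x(h_1)\ge h_1\big(v(h_1)-v(h_2)\big)\ge0$ for $h_1<h_2$.
\item[(ii)] If $\Sigma$ is an essential component of $\Sigma_h$, then $(\overline{\Omega'\smallsetminus D_h},\Sigma,h)$ is admissible.
\item[(iii)] For such $\Sigma$ we have $I(\Sigma)\le q_L(|\Sigma|,h)\big(\fint_\Sigma\omega\big)^2$, and $\mm_L(\cdot,h)$ is nondecreasing on $[|\Sigma|,\infty)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Comparison with thin collars of $\Sigma'$ gives $x(h)\le|\Sigma'|$. Write $D_i=D_{h_i}$. Submodularity of perimeter gives
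\[
\cF_{h_1}(D_1\cup D_2)+\cF_{h_2}(D_1\cap D_2)\le\cF_{h_1}(D_1)+\cF_{h_2}(D_2)-(h_2-h_1)\int_{D_2\smallsetminus D_1}\omega ,
\]
so $D_2\subset D_1$. The claim follows from $\cF_{h_1}(D_1)\le\cF_{h_1}(D_2)$ and $\psi\ge0$.

(ii) Only the last condition needs proof. Let $U_s=\{\vartheta>s\}$, and compare $D_h$ with the union of $D_h\smallsetminus U_s$ and a thin collar of $\Sigma'$. For almost every $s$ this gives
\[
|\Sigma_h\cap U_s|\le|\Sigma'\cap U_s|+|\{\vartheta=s\}\cap D_h| .
\]
Integrating in $s$ yields $\int_{\Sigma_h}\vartheta\le\int_{\Sigma'}\vartheta+\int_{D_h}|\nabla\vartheta|$, as required.

(iii) By the Gauss equation, $|\mathrm{II}|^2+\ric(\nu,\nu)$ is at least $\frac12R+\frac34H^2$ minus the Gauss curvature. Since $\Sigma$ has genus at least $\gen$, Proposition \ref{deform} and (ii) give
\[
0\le I(\Sigma)\le q_1(|\Sigma|,h)+\eta|\Sigma|+27\eta,\qquad \int_\Sigma\omega\ge|\Sigma|-\eta .
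\]
Also $A/2\le|\Sigma|\le|S|_g+1$. Hence $I(\Sigma)(\fint_\Sigma\omega)^{-2}\le q_1+C\eta\le q_L$ for a suitable $L$. In particular $q_L(|\Sigma|,h)\ge0$. As $q_L$ is nondecreasing in $x$, the last assertion follows from \eqref{dm}.
\end{proof}

\subsection{Monotonicity of the Hawking mass}

\begin{lem}\label{mono}
If $\Sigma_h$ is connected for all $h$ in an open interval, then $\mm_L(x(h),h)$ is nondecreasing on that interval.
\end{lem}

\begin{proof}
The function $\cF(h)=\cF_h(D_h)$ is concave, and $v(h)$ is a supergradient. Let $h$ be a point where the monotone functions $x$ and $v$ are differentiable. Then
\[
\cF(h+s)=\cF(h)+sv(h)+\tfrac12s^2v'(h)+o(s^2).
\]
For $\kappa\in\rr$, move $\Sigma_h$ a distance $\kappa s$ along $\nu$ and use the result as a competitor for $\cF_{h+s}$. Comparing terms of order $s^2$ gives
\[
v'(h)\le\kappa^2I(\Sigma_h)-2\kappa\int_{\Sigma_h}\omega .
\]
Since $\kappa$ is arbitrary, $I(\Sigma_h)>0$ and $-v'\ge(\int_{\Sigma_h}\omega)^2/I(\Sigma_h)\ge x^2/q_L$. By Lemma \ref{bubbles}(i), $x'\ge-hv'$, so $q_Lx'\ge hx^2$. By \eqref{dm}, $\mm_L(x(h),h)$ has nonnegative derivative almost everywhere.

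By Lemma \ref{bubbles}(i) and (iii), $\mm_L(x(h),h)+Ch$ is nondecreasing. So the singular part of the derivative is also nonnegative.
\end{proof}

When $\Sigma_h$ is disconnected we keep one essential component and start again. The next lemma organizes this. Let $\mm_*=\min\{\mm_L(x,0):x\ge(1-\eta)A\}$.

\begin{lem}\label{all}
Every admissible triple satisfies $\mm_L(|\Sigma'|,h')\ge\mm_*$.
\end{lem}

\begin{proof}
By the monotonicity formula, there is $c_0>0$ such that every closed surface in $\Omega_0$ with $|H|\le2+\max\psi$ has area at least $c_0$. If the lemma fails, choose a counterexample for which $|\Sigma'|$ is within $c_0/2$ of the infimum over all counterexamples.

Let $h_*$ be the supremum of those $h\in(0,h')$ for which $\Sigma_h$ is disconnected, and let $h_*=0$ if there are none. Put $x_*=\lim_{h\downarrow h_*}x(h)$ if $h_*<h'$, and $x_*=|\Sigma'|$ otherwise. For $h\in(h_*,h')$, Lemmas \ref{bubbles} and \ref{mono} give
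\[
\mm_L(x_*,h_*)\le\mm_L(x(h),h)\le\mm_L(|\Sigma'|,h).
\]
Letting $h\uparrow h'$, we obtain $\mm_L(x_*,h_*)<\mm_*$. This also holds if $h_*=h'$.

Essential surfaces have area at least $(1-\eta)A$, so $x_*\ge(1-\eta)A$, and therefore $h_*>0$. Choose $h\le h_*$ such that $\Sigma_h$ is disconnected and $\mm_L(x_*,h)<\mm_*$. An essential component $\Sigma$ of $\Sigma_h$ has area at most $x_*-c_0\le|\Sigma'|-c_0$. By Lemma \ref{bubbles}(ii) and (iii) it gives another counterexample. This contradicts the choice of $\Sigma'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Apply Lemma \ref{all} to $(\Omega_0,S,h_0-\eta)$ and let $\eta\to0$. Then $L\to1$, $|S|_{\tilde g}\to|S|_g$ and $\mm_*\to\mm(A_+,0)$.
\end{proof}

\section{The deformation: Proof of Proposition \ref{deform}}\label{deformation}

In this section unmarked quantities refer to $g$. Until Section \ref{finish}, $(\Omega,g,K)$ is a smooth compact initial data set, and no energy condition is assumed.

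\subsection{A scalar curvature identity}

Fix $\eps\in(0,\frac12)$. Given functions $f$ and $u$, define
\begin{gather*}
\phi=e^u,\qquad \bar g=g+\phi^2df^2,\qquad W=\sqrt{1+\phi^2|\nabla f|^2},\qquad N=\phi W,\\
w=\frac{\phi\nabla f}{W},\qquad a=|w|,\qquad Z=\log W+\eps u,\qquad
\cA=g-\frac{1+\eps}{\eps+a^2}\,w\otimes w .
\end{gather*}
Thus $1-a^2=W^{-2}$ and $\bar g^{-1}=g^{-1}-w\otimes w$. At a given point write $w=a\nu$ with $|\nu|=1$, taking any $\nu$ if $a=0$. The symbol $\perp$ refers to the plane orthogonal to $\nu$. The tensor $\cA$ is the identity on that plane, and its eigenvalue along $\nu$ is
\[
\lambda=\frac{\eps W^{-2}}{\eps+a^2}\in(0,W^{-2}] .
\]
Next define
\begin{gather*}
E=\frac\phi W\nabla^2f-K,\qquad B=E+du\otimes w+w\otimes du,\qquad F=\langle\cA,E\rangle,\\
X=\cA\big(\nabla Z-K(w)\big),\qquad
Q=\tfrac12\big(|B|^2-(\tr B)^2\big)+F\tr B+\eps|du|_{\bar g}^2 .
\end{gather*}
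All of these are smooth expressions in $f$, $u$ and their derivatives.

\begin{lem}\label{identity}
The scalar curvature of $\bar g$ satisfies
\begin{equation}\label{scal}
\tfrac12\bar R=\sigma-J(w)+F\tr K+w(F)+Q+\eps\bar\Delta u-N^{-1}\Div(NX).
\end{equation}
Moreover,
\begin{gather}
\eps^2|du|^2_{\bar g}\le3Q,\label{Q1}\\
|E_{\perp\perp}|^2+|E_{\nu\perp}|^2+W^{-2}E_{\nu\nu}^2+|du|_{\bar g}^2\le C_\eps Q .\label{Q2}
\end{gather}
\end{lem}

\begin{proof}
We first derive the identity of \cite{BK} in the form used in \cite{O-max}. In the static spacetime $-\phi^2dt^2+\bar g$, the graph $t=f$ has induced metric $g$. If $\mathbf n$ is its future unit normal, then $\partial_t=N\mathbf n-Nw$. By the Killing equation, its second fundamental form is
\[
\Pi=N^{-1}\operatorname{sym}\nabla(Nw)=B+K .
\]
The Einstein tensor of a static metric satisfies $G(\partial_t,\mathbf n)=\frac12N\bar R$. So the Gauss and Codazzi equations of the graph give
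\[
\bar R=R+(\tr\Pi)^2-|\Pi|^2-2\Div\big(\Pi-(\tr\Pi)g\big)(w).
\]
Let $B'=B-(\tr B)g$. Since $N^{-1}\Div(NB'(w))=(\Div B')(w)+\langle B',\Pi\rangle$, this becomes
\begin{equation}\label{BK}
\tfrac12\bar R=\sigma-J(w)+\tfrac12\big(|B|^2-(\tr B)^2\big)-N^{-1}\Div\big(NB'(w)\big).
\end{equation}

Put $T=\tr_\perp E$ and $z=\lambda E_{\nu\nu}$, so that $F=T+z$. Differentiating $Z$ gives
\begin{equation}\label{dZ}
\nabla Z-K(w)=E(w)+(a^2+\eps)\nabla u .
\end{equation}
Therefore
\begin{equation}\label{X}
X_\perp=aB_{\nu\perp}+\eps\nabla^\perp u,\qquad X_\nu=az+\eps W^{-2}u_\nu .
\end{equation}
Equivalently, $X=B'(w)+Fw+\eps\bar\nabla u$. Insert this in \eqref{BK}, and use
\[
\Div(Nw)=N\tr(B+K),\qquad N^{-1}\Div(N\bar\nabla u)=\bar\Delta u+|du|^2_{\bar g}.
\]
The result is \eqref{scal}.

Finally, expand $Q$ using $B_{\nu\nu}=z/\lambda+2au_\nu$ and $T=F-z$. With $\mathring E$ the trace-free part of $E_{\perp\perp}$, we find
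\[
Q=\tfrac12|\mathring E|^2+|B_{\nu\perp}|^2+\eps|\nabla^\perp u|^2
+\Big[\tfrac34F^2-\tfrac12Fz+\big(W^2-\tfrac14\big)z^2\Big]+\eps^{-1}W^2X_\nu^2 .
\]
The bracket is at least $\frac12F^2+\frac12W^2z^2$. By \eqref{X} and Cauchy--Schwarz,
\[
\eps^2W^{-2}u_\nu^2=W^2(X_\nu-az)^2\le(2+\eps)\,W^2\big(\eps^{-1}X_\nu^2+\tfrac12z^2\big).
\]
This proves \eqref{Q1}. Inequality \eqref{Q2} follows from $T=F-z$, $E_{\nu\perp}=B_{\nu\perp}-a\nabla^\perp u$ and $W^{-1}E_{\nu\nu}=(1+a^2/\eps)Wz$.
\end{proof}

Suppose that $f$ is constant on a boundary component with outward normal $n$. Then $w=a_nn$ with $|a_n|=a$, and $T=a_nH-P$. So \eqref{X} gives
\begin{equation}\label{Xn}
\langle X,n\rangle=a_n(F+P)-a^2H+\eps W^{-2}\partial_nu .
\end{equation}

\subsection{The system and its first estimates}

Let $c$ be a locally constant function on $\partial\Omega$, and assume that
\begin{equation}\label{convex}
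H>|P|+|c|\quad\text{on }\partial\Omega .
\end{equation}
Let $\eta,\delta,\tau\in(0,1)$, and take $\eps\le\eta$ so small that $\sqrt\eps\max|K|<\delta$. Choose two smooth nondecreasing functions on $\rr$:
\begin{itemize}
\item $\zeta$ vanishes on $(-\infty,\eta]$ and satisfies $\zeta'\le1$ and $\zeta(s)\ge s-2\eta$;
\item $\beta$ equals $-C_0/\eps$ on $(-\infty,0]$ and $\delta$ on $[1,\infty)$, and its zero $u_0$ is simple.
\end{itemize}
The constant $C_0$ is fixed in Lemma \ref{floor}. We consider the system
\begin{equation}\label{system}
\begin{aligned}
F&=\tau f &&\text{in }\Omega,\\
N^{-1}\Div(NX)&=\tfrac18\big(Q+\tau w(f)\big)+\beta(u)+\zeta(\eps u) &&\text{in }\Omega,\\
\tau f&=c,\qquad\langle X,n\rangle=-\beta(u) &&\text{on }\partial\Omega .
\end{aligned}
\end{equation}
Note that $Nw(f)=W^2-1\ge0$. For a solution, \eqref{scal} reads
\begin{equation}\label{scal2}
\tfrac12\bar R=\sigma-J(w)+F\tr K+\tfrac78\big(Q+\tau w(f)\big)+\eps\bar\Delta u-\beta(u)-\zeta(\eps u).
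\end{equation}
The estimates below concern smooth solutions. They hold with the same constants if $(K,c)$ is replaced by $(sK,sc)$, $0\le s\le1$.

\begin{lem}\label{floor}
We have $|F|\le C_1:=\max|c|+\max|\tr K|$. If $C_0$ is large, depending only on $(\Omega,g,K,c)$, then $u>0$.
\end{lem}

\begin{proof}
At an interior critical point of $f$ we have $\tau f=\phi\Delta f-\tr K$, which gives the first claim.

Suppose that $u$ has a minimum with $u\le0$. If it lies on the boundary, then $\partial_nu\le0$, and \eqref{Xn} gives $C_0/\eps\le|c|+|P|$. This is false for large $C_0$. If it lies in the interior, \eqref{scal2} gives $\frac12\bar R\ge C_0/\eps-C$ there. Here and in the rest of the proof, constants depend only on $(\Omega,g,K,c)$.

For an upper bound, regard $\bar g$ as the metric of the graph of $f$ in the Riemannian warped product $g+\phi^2dt^2$. At our point $du=0$, so the second fundamental form is $\pm\Pi=\pm(E+K)$. The Gauss equation gives
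\begin{align*}
\bar R&=R-2\ric(w,w)-2a^2\tr_\perp\nabla^2u+(\tr_{\bar g}\Pi)^2-|\Pi|^2_{\bar g}\\
&\le C+\tfrac12(\tr_\perp\Pi)^2+2(\tr_\perp\Pi)\,W^{-2}\Pi_{\nu\nu}.
\end{align*}
Put $p=1+a^2/\eps$. Then $\tr_\perp\Pi=-z+O(1)$ and $W^{-2}\Pi_{\nu\nu}=pz+O(1)$. Hence
\[
\bar R\le C-\tfrac32pz^2+Cp|z|\le C/\eps .
\]
For large $C_0$ this is a contradiction.
\end{proof}

We fix such a $C_0$, so that $\phi\ge1$. Let $\varrho$ be the distance to $\partial\Omega$. In a collar, extend $H=-\Delta\varrho$ and $P$ using the level sets of $\varrho$.

\begin{lem}\label{barrier}
If $F-\Theta(\varrho)$ has a local minimum at an interior point of the collar where $\Theta'<0$, then at that point
\begin{equation}\label{touch}
F\ge H-P-\frac{C\tau^2}{\Theta'^2}\left(1+\Big|\frac{\Theta''}{\Theta'}\Big|\right).
\end{equation}
Moreover $|\nabla f|\le C/\tau$ on $\partial\Omega$. The constants depend only on $(\Omega,g,K,c)$.
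\end{lem}

\begin{proof}
At the point in question $\tau\nabla f=\Theta'\nabla\varrho$, and
\[
\frac\phi W\nabla^2f\ge-a\nabla^2\varrho-\Big|\frac{\Theta''}{\Theta'}\Big|\,d\varrho^2 .
\]
Hence $F\ge aH-P-\lambda(|\Theta''/\Theta'|+|K|)$. Both $1-a$ and $\lambda$ are at most $W^{-2}\le\tau^2/\Theta'^2$, which gives \eqref{touch}.

Now take $\Theta=c-\Lambda\varrho$ on a closed collar where \eqref{convex} still holds. For large $\Lambda$ we have $F\ge\Theta$ on both sides of the collar. At a negative minimum of $F-\Theta$ we would have $F<c$, whereas \eqref{touch} gives $F>|c|$. So $F\ge c-\Lambda\varrho$. The first equation of \eqref{system} is invariant under $(f,K)\mapsto(-f,-K)$, so also $F\le c+\Lambda\varrho$.
\end{proof}

\begin{lem}\label{integral}
There is a constant $C$ independent of $\eps$ such that
\[
\int_\Omega N(1+Q)+\int_{\partial\Omega}N\le C\eps^{-2}.
\]
\end{lem}

\begin{proof}
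The divergence theorem and $\zeta\ge0$ give
\[
\int_\Omega\Big(\tfrac18NQ+\tfrac\tau8(W^2-1)+N\beta(u)\Big)+\int_{\partial\Omega}N\beta(u)\le0 .
\]
Where $u\ge1$ we have $\beta=\delta$. Where $u<1$ we have $N(\delta-\beta)\le CW/\eps$. In the interior this is at most $\frac\tau8(W^2-1)+C\eps^{-2}$. On the boundary it is at most $C/\eps$, by Lemma \ref{barrier}.
\end{proof}

\subsection{Existence}

In this subsection all parameters are fixed, and constants may depend on them.

\begin{lem}\label{Zbound}
We have $u+|\nabla f|\le C$.
\end{lem}

\begin{proof}
Since $u>0$, it suffices to bound $Z$ at its maximum. Suppose first that the maximum lies on the boundary. Since $a\lambda\le\sqrt\eps$, we have there
\[
-\beta(u)=\lambda\big(\partial_nZ-K(w,n)\big)\ge-a\lambda|K|>-\delta .
\]
So $u<1$, and Lemma \ref{barrier} bounds $Z$.

At an interior maximum put $Y=\cA(K(w))$. There $\nabla\log N=(1-\eps)\nabla u$, so
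\[
N^{-1}\Div(NX)\le-\Div Y-(1-\eps)\langle Y,\nabla u\rangle .
\]
Since $|Y|\le C$ and $|Y_\nu|\le CW^{-2}$, the last term is at most $C|du|_{\bar g}$. The vector $Y$ is a smooth function of the point and of $w$ in the closed unit ball, so $|\Div Y|\le C(1+|\nabla w|)$. Also
\[
\nabla_\xi w=(\mathrm{id}-w\otimes w)\big((E+K)(\xi)+\xi(u)w\big),
\]
so $|\nabla w|\le C(1+\sqrt Q)$ by \eqref{Q2}. The second equation now gives
\[
\tfrac18\big(Q+\tau w(f)\big)+\zeta(\eps u)\le C(1+\sqrt Q).
\]
This bounds $\zeta(\eps u)$ and $w(f)=(W-W^{-1})/\phi$. Hence it bounds $u$, then $W$, and then $Z$.
\end{proof}

The function $u\mapsto\eps u+\frac12\log(1+e^{2u}|\nabla f|^2)$ is a diffeomorphism of $\rr$. So $u$, $N$ and $\cA$ are smooth functions of $(Z,\nabla f)$, and we may take $(f,Z)$ as the unknowns. By Lemma \ref{Zbound}, both equations are uniformly elliptic. The second is quadratic in $\nabla^2f$ and $\nabla Z$. We control these by blowing up, using the following Liouville theorem.

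\begin{lem}\label{liouville}
On Euclidean $\rr^3$, let $Z$ and $\nabla f$ be bounded and Lipschitz, and put $\mathcal E=|\nabla^2f|^2+|\nabla Z|^2$. Suppose that $\langle\cA,\nabla^2f\rangle=0$ almost everywhere and that, weakly,
\[
C^{-1}\mathcal E\le\Div(N\cA\nabla Z)\le C\mathcal E .
\]
Then $\mathcal E=0$.
\end{lem}

\begin{proof}
The function $y=\sup Z-Z$ is a bounded nonnegative supersolution with infimum zero. By the weak Harnack inequality \cite[Theorem 8.18]{GT}, $\fint_{B_r}y^2\to0$ as $r\to\infty$. The logarithmic Caccioppoli inequality gives $\int_{B_r}|\nabla y|^2(y+s)^{-2}\le Cr$ for all $s>0$. By Cauchy--Schwarz, $\int_{B_r}|\nabla Z|=o(r^2)$. Testing the lower bound with a cutoff function, we get
\[
\int_{B_r}\mathcal E\le\frac Cr\int_{B_{2r}}|\nabla Z|=o(r).
\]
By the Poincar\'e inequality, the mean square oscillation of $\cA$ on $B_r$ tends to zero.

Next we use the familiar comparison with constant coefficients. Let $\Phi(r)$ be the mean square oscillation of $\nabla f$ on $B_r$. We claim that, for a small fixed $\theta$,
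\begin{equation}\label{decay}
\Phi(\theta r)\le\tfrac12\Phi(r)\quad\text{for all large }r .
\end{equation}
Suppose that this fails along $r_j\to\infty$. Rescale $B_{r_j}$ to $B_1$, subtract an affine function from $f$, and normalize. This gives functions $f_j$ such that $f_j$ and $\nabla f_j$ have average zero, $\fint_{B_1}|\nabla f_j|^2=1$, and $\langle\cA_j,\nabla^2f_j\rangle=0$. Along a subsequence, $\cA_j$ converges in $L^2$ to a constant matrix.

The eigenvalues of $\cA_j$ are $1,1,\lambda$, with $\lambda\in[\lambda_0,1]$ for some $\lambda_0>0$. Hence $|\Delta f_j|\le(1-\lambda_0)|\nabla^2f_j|$, which is a Cordes condition. For a cutoff function $\xi$, integration by parts gives
\[
\int\xi^2|\nabla^2f_j|^2\le\int\xi^2(\Delta f_j)^2+C\int\xi|\nabla\xi||\nabla f_j||\nabla^2f_j| .
\]
So $f_j$ is bounded in $W^{2,2}_{\rm loc}$. A subsequence converges weakly in that space, and strongly in $W^{1,2}_{\rm loc}$, to a solution of an elliptic equation with constant coefficients. The gradient of the limit has mean square oscillation at most $C\theta^2$ on $B_\theta$, where $C$ depends only on $\lambda_0$. If $C\theta^2<\frac12$, this is a contradiction, and \eqref{decay} follows.

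Since $\Phi$ is bounded, iterating \eqref{decay} gives $\Phi(r)\le2^{-j}\Phi(\theta^{-j}r)\to0$ for large $r$. So $f$ is affine. Now $\Div(N\cA\nabla Z)\le C|\nabla Z|^2$, and $e^{-\kappa Z}$ is a subsolution for large $\kappa$. By the weak Harnack inequality again, the averages of $Z$ on large balls tend to $\inf Z$ as well as to $\sup Z$. So $Z$ is constant.
\end{proof}

\begin{lem}\label{C2}
Solutions $(f,Z)$ of \eqref{system} are uniformly bounded in $\mathcal X=C^{2,1/2}(\Omega)\times C^{1,1/2}(\Omega)$.
\end{lem}

\begin{proof}
Suppose first that $|\nabla^2f|+|\nabla Z|$ is bounded. Then the equation for $f$ has Lipschitz coefficients and right side, with locally constant Dirichlet data. The equation for $Z$ has Lipschitz leading coefficients, bounded remaining terms, and Lipschitz Neumann data
\[
\partial_nZ=K(w,n)-\beta(u)/\lambda .
\]
The Schauder and $W^{2,p}$ estimates then give the conclusion.

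So suppose that $\Lambda_j=\max(|\nabla^2f_j|+|\nabla Z_j|)\to\infty$ along a sequence of solutions, with the maximum attained at $x_j$. Replace $g$ by $\Lambda_j^2g$ and $f_j$ by $\Lambda_j(f_j-f_j(x_j))$. This leaves $|\nabla f_j|$, $Z_j$ and $u_j$ unchanged, and now $|\nabla^2f_j|+|\nabla Z_j|\le1$, with equality at $x_j$. The estimates just described apply locally. So a subsequence converges in $C^2_{\rm loc}\times C^1_{\rm loc}$, on $\rr^3$ or on a closed half-space, to a pair with $\mathcal E\not\equiv0$.

The terms involving $K$, $\tau$, $\beta$ and $\zeta$ vanish in the limit, which satisfies
\[
\langle\cA,\nabla^2f\rangle=0,\qquad \Div(N\cA\nabla Z)=\tfrac18NQ ,
\]
with $Q$ computed for $K=0$. By \eqref{Q2} and \eqref{dZ}, this $Q$ is comparable to $\mathcal E$. On the boundary of a half-space, $f$ is constant and $\partial_nZ=0$. In that case subtract the constant, and reflect $f$ oddly and $Z$ evenly. Both equations are invariant under this reflection and the conormal derivative of $Z$ vanishes, so they hold on $\rr^3$ in the sense of Lemma \ref{liouville}. That lemma gives a contradiction.
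\end{proof}

\begin{lem}\label{exist}
The system \eqref{system} has a smooth solution.
\end{lem}

\begin{proof}
For $s\in[0,1]$, use the data $(sK,sc)$. Given $(f,Z)\in\mathcal X$, compute from it all the coefficients, and the right side $\mathcal R$ of the second equation. Let $\mathcal T_s(f,Z)=(f',Z')$ solve the linear problems
\begin{align*}
\Big\langle\cA,\frac\phi W\nabla^2f'-sK\Big\rangle&=\tau f', & \tau f'|_{\partial\Omega}&=sc,\\
\Div(NX')-Z'&=N\mathcal R-Z, & \langle X',n\rangle|_{\partial\Omega}&=-\beta(u),
\end{align*}
where $X'=\cA(\nabla Z'-sK(w))$. They have unique solutions in $C^{3,1/2}\times C^{2,1/2}$ by \cite[Chapter 6]{GT}. So $\mathcal T_s$ is a compact homotopy of $C^1$ maps of $\mathcal X$. Its fixed points solve \eqref{system}, are smooth by bootstrapping, and are bounded by Lemma \ref{C2}.

When $s=0$ we always have $f'=0$. A fixed point therefore has $f=0$, $Z=\eps u$, and
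\[
\eps\Delta u+\tfrac78\eps|\nabla u|^2=\beta(u)+\zeta(\eps u),\qquad \eps\,\partial_nu=-\beta(u).
\]
Inspecting the maximum and minimum of $u$ shows that $u\equiv u_0$. The linearized problem is $\dot f=0$, $\eps\Delta\dot u=\beta'(u_0)\dot u$ and $\eps\,\partial_n\dot u=-\beta'(u_0)\dot u$. It has only the zero solution. So the Leray--Schauder degree on a large ball is $\pm1$, and $\mathcal T_1$ has a fixed point.
\end{proof}

\subsection{Construction of the metric}\label{finish}

\begin{proof}[Proof of Proposition \ref{deform}]
It suffices to obtain the conclusions with a fixed multiple of $\eta$ in place of $\eta$. We will choose $\delta$, $\tau$ and $\eps$ in this order. Let $\Gamma=\partial\Omega\smallsetminus S$. We describe the construction near a component of $\Gamma$ with $H\ge P$. Near a component with $H\ge-P$, reverse the signs of $K$, $c$ and $f$.

\medskip\noindent\emph{Preparing the data.}
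Subtract a small multiple of $g$ from $K$ near the component, using a cutoff function. Then approximate in $C^2\times C^1$ by smooth data. Changing $g$ by at most a factor $1\pm\eta$, we arrange that
\[
\sigma\ge|J|-3-\eta\ \text{ in }\Omega,\qquad H>\sqrt{(h_0-\eta)^2+P^2}\ \text{ on }S,
\]
and that $H-P>0$ on a collar $\{\varrho\le2\varrho_1\}$ of the component.

Next we modify the data near the trapped boundary, in the spirit of \cite{AM}. In the collar write $g=d\varrho^2+g_\varrho$ and replace $g_\varrho$ by $e^{2\xi(\varrho)}g_\varrho$. Here $\xi$ is uniformly small, nonincreasing, supported in $[0,\varrho_1]$, and $\xi'(0)$ is very negative. This adds $-2\xi'$ to $H$ and multiplies $P$ by $e^{-2\xi}$. So $H-P$ stays positive on the collar, and now $H>|P|$ on $\Gamma$. The energy condition and the comparison with the original metric will be used only outside $\{\varrho\le\varrho_1\}$.

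Put $c=0$ on $S$ and $c=2\delta$ on the component. Take $\delta$ so small that \eqref{convex} holds, that $H-P\ge3\delta$ on the collar, and that
\[
\delta(1+\max|\tr K|)\le\eta,\qquad H-\delta\ge\sqrt{(h_0-\eta)^2+P^2}\ \text{ on }S .
\]
Let $(f,u)$ solve \eqref{system}, and set
\[
\tilde g=e^{\eps u}\bar g\ge g,\qquad \omega=e^{-\zeta(\eps u)},\qquad \vartheta=\vartheta_0(\eps u).
\]
Here $\vartheta_0$ is a fixed smooth function with values in $[0,1]$, equal to $0$ on $(-\infty,\eta/2]$ and to $1$ on $[\eta,\infty)$.

\medskip\noindent\emph{The inner boundary.}
Fix a smooth $\Theta$ on $[0,2\varrho_1]$ with
\[
\Theta'<0,\qquad\Theta(0)=2\delta,\qquad\Theta(\varrho_1)=\delta,\qquad\Theta(2\varrho_1)=-C_1 .
\]
For small $\tau$, independent of $\eps$, inequality \eqref{touch} excludes a negative minimum of $F-\Theta$. Hence $|F|\ge\delta$ wherever we modified the metric by $\xi$.

Fix a smooth nondecreasing $\Psi\colon[0,1)\to[0,\infty)$ that vanishes near $0$ and equals $(1-s)^{-1}$ near $1$. Then $\Psi'\le C(1+\Psi^2)$. Choose a regular value $\delta_1\in(\delta/2,\delta)$ of $|F|$, and set $\psi=\Psi(|F|/\delta_1)$ on $\{|F|<\delta_1\}$. Since $|dF|_{\tilde g}\le\tau|\nabla f|/W\le\tau$, we have
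\begin{equation}\label{shield}
\tfrac34\psi^2-|d\psi|_{\tilde g}\ge-\eta
\end{equation}
for small $\tau$, again independent of $\eps$. We now fix $\tau$.

Let $\Omega_0$ be the component of $\{|F|\le\delta_2\}$ containing $S$, with $\delta_2$ slightly less than $\delta_1$. As $\delta_2\uparrow\delta_1$, the level sets have bounded mean curvature while $\psi\to\infty$ on them. So we can arrange that $\tilde H+\psi>0$ on $\partial\Omega_0\smallsetminus S$.

\medskip\noindent\emph{The outer boundary.}
On $S$ we have $f=0$ and $\psi=0$. The metrics $g$ and $\bar g$ induce the same metric on $S$, and $\bar H=H/W$. By \eqref{Xn} and $\beta\le\delta$,
\[
e^{\eps u/2}\tilde H=\frac{H+\eps\,\partial_nu}{W}=W\big(H-\beta(u)-a_nP\big)\ge\sqrt{(H-\delta)^2-P^2}\ge h_0-\eta .
\]
The first inequality uses $W^2-(Wa_n)^2=1$. Since $\omega\le e^{2\eta-\eps u}$ and $u>0$, it follows that $\tilde H\ge e^{-2\eta}(h_0-\eta)\omega$.

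\medskip\noindent\emph{The scalar curvature.}
The conformal change formula reads
\[
\tfrac12e^{\eps u}\tilde R=\tfrac12\bar R-\eps\bar\Delta u-\tfrac14\eps^2|du|^2_{\bar g}.
\]
On $\Omega_0$ we have $|F|\le\delta$, $\beta\le\delta$ and $\zeta(\eps u)\le\eps u$. So \eqref{scal2} and \eqref{Q1} give
\[
\tfrac12e^{\eps u}\tilde R\ge-3-2\eta-\eps u+\tfrac1{24}\eps^2|du|^2_{\bar g},
\]
and hence
\[
\tfrac12\tilde R\ge-3-2\eta+\tfrac1{24}\eps^2|du|^2_{\tilde g}.
\]
Where $\vartheta<1$ we have $\omega=1$ and $d\omega=0$. In particular $\omega\ge1-\vartheta$ everywhere. Where $\vartheta=1$ we have, for $h\in[0,2]$,
\[
h|d\omega|_{\tilde g}\le2\eps|du|_{\tilde g}\le\tfrac1{24}\eps^2|du|^2_{\tilde g}+24,\qquad
\tfrac34h^2\omega^2\ge\tfrac34h^2-3 .
\]
Together with \eqref{shield} and $h\omega\psi\ge0$, these inequalities give (b).

\medskip\noindent\emph{The exceptional set.}
On the support of $\vartheta$ we have $u\ge\eta/(2\eps)$, and so $e^{\eps u}W\le e^{-\eta/(4\eps)}N$. By \eqref{Q1} and Lemma \ref{integral},
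\begin{align*}
\int_S\vartheta\,dA_{\tilde g}+\int_{\Omega_0}|d\vartheta|_{\tilde g}\,dV_{\tilde g}
&=\int_S\vartheta e^{\eps u}+\int_{\Omega_0}|\vartheta_0'(\eps u)|\,\eps|du|_{\bar g}\,e^{\eps u}W\\
&\le Ce^{-\eta/(4\eps)}\left(\int_SN+\int_\Omega N(1+Q)\right)\\
&\le C\eps^{-2}e^{-\eta/(4\eps)},
\end{align*}
with $C$ independent of $\eps$. For small $\eps$ this is at most $\eta$, which is (c). Finally,
\[
|S|_{\tilde g}\le e^\eta|S|_g+\int_S\vartheta\,dA_{\tilde g},
\]
which completes the proof of (a).
\end{proof}

\end{document}
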